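\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\advance\textwidth by 1.2in \advance\oddsidemargin by -.6in \advance\evensidemargin by -.6in
\newtheorem{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bU}{\hat{\mathbf U}}
\newcommand{\bw}{\boldsymbol\omega}
\newcommand{\bp}{\boldsymbol\pi}
\newcommand{\bal}{\boldsymbol\alpha}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\wedg}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
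\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Imaginary modules and reductive groups]{Imaginary modules for quantum affine algebras, reductive groups and Schur--Weyl duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a simple finite--dimensional module for a quantum affine algebra of type $A$, $D$ or $E$, and suppose that the normalized $R$--matrix of $V$ with itself has no pole at $1$. We prove that the tensor powers of $V$ are semisimple and generate the category of polynomial representations of a connected reductive group. The module is real precisely when this group is $\C^\times$. The theorem holds for commuting families as well, and the clusters of a monoidal categorification give tori. If $V\otimes V$ has length two, the group is a general linear group, and all tensor powers of $V$ obey Schur--Weyl duality. We show that the imaginary module found by Brito and Chari in the tensor product of a (higher order) Kirillov--Reshetikhin module of length $r$ with its dual has group $GL_r$, when the spectral parameters are sufficiently close. The composition factors of that tensor product are then the exterior powers of the imaginary module.
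\end{abstract}
\maketitle

\section*{Introduction}
The monoidal categorifications of Hernandez and Leclerc \cite{HL} are built from real modules, that is, simple modules with a simple tensor square. A commuting family of real modules behaves like a set of characters of a torus, since all its tensor products are simple. The other simple modules are called imaginary. Leclerc \cite{Le} discovered the first ones. Many more were found by Lapid and M\'inguez \cite{LM18}, Brito and Chari \cite{BC}, Brito and Moura \cite{BM}, and Lee and Park \cite{LP}. The emphasis in these papers is on producing imaginary modules. Our concern is with what replaces the torus once a module is imaginary.

A few cases point to an answer. A three--term recursion for the modules attached to the powers of Leclerc's Drinfeld polynomial appears in \cite{ALS} (see also \cite{CDFL}). Sakamoto has classified the imaginary modules in categories of affine cluster type (see the account in \cite{LP}). In other monoidal categories, Kleshchev and Muth \cite{KM} established a Schur--Weyl duality for certain modules over quiver Hecke algebras of affine type, and the representations of $GL_n$ lie inside the cluster category of Cautis and Williams \cite{CW}.

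We call a simple module $V$ \emph{tame} if its normalized $R$--matrix $R_{V,V}(z)$ is regular at $z=1$. Real modules are tame, and so is any $V$ whose tensor square is multiplicity free. In type $A$, a theorem of Droschl \cite[Theorem 2.2]{Dr} shows, after affine Schur--Weyl duality, that every pseudorigid multisegment gives a tame module. Lapid and Shusterman \cite{LS} have studied these multisegments and left their representation theory open.

Theorem \ref{main}, proved in Section \ref{sec2}, attaches to a tame module $V$ in simply--laced type a connected reductive group $G$ and an irreducible representation $U$ of $G$. The tensor powers of $V$ are semisimple and decompose exactly as those of $U$ do. Drinfeld polynomials multiply when highest weights add. Thus the Jordan--H\"older multiplicities, which in general are governed by Kazhdan--Lusztig type polynomials, become tensor product multiplicities for $G$. The $q$--characters of the constituents become values of Weyl's character formula. The module $V$ is imaginary if and only if $G$ is not abelian. The theorem is proved for commuting families, so that reductive groups appear as non--abelian clusters.

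In Section \ref{sec3} we compute the group for modules of Brito and Chari. They showed that the tensor product of a higher order Kirillov--Reshetikhin module $W$ with its dual has an imaginary composition factor $V$. When the $r$ spectral parameters of $W$ lie in a short enough interval, Theorem \ref{kr} shows that $G=GL_r$ and that
$$[W\otimes{}^*W]=1+[V]+[\wedg^2V]+\cdots+[\wedg^rV].$$
It also gives the Drinfeld polynomial and a determinantal character formula for each constituent of each tensor power of $V$. Leclerc's example is the case $r=2$, and every $GL_r$ occurs.

The proof of Theorem \ref{main} has three steps. We first obtain semisimplicity, together with a parity condition on the constituents, from graded quiver varieties. Next we use the parity condition to show that the symmetry given by the $R$--matrix has no odd part, so that a high exterior power of $V$ vanishes. Finally we invert the determinant and apply Deligne's theorem \cite{De}. The first step rests on the geometry of tensor products developed in \cite{Na2,VV}. The principle that Lefschetz type theorems control the poles of $R$--matrices is due to Fujita and Hernandez \cite{FH}. For $p$--adic $GL_n$, Droschl has identified the pole order with an extreme cohomological degree \cite[Theorem 2.1]{Dr}. Proposition \ref{ss} is a weak form of this principle, which we prove in the generality we need.

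Several questions remain. We say nothing about modules for which $R_{V,V}(z)$ has a pole, or about the non--simply--laced types. We do not determine which reductive groups occur for a given Dynkin diagram. The conjecture that every real module is a cluster monomial is not addressed here.

\section{Preliminaries}
This section fixes notation and states the known results used in Section \ref{sec2}.

\subsection{The category $\mathscr F$}\label{cat}
Let $q\in\C^\times$ not be a root of unity. Let $\bU$ be the quantum loop algebra of a simple Lie algebra of type $A$, $D$ or $E$. Its set of nodes is $I$, and $i\sim j$ means that $i$ and $j$ are adjacent. As in \cite{BC}, let $\cP$ (resp. $\cP^+$) be the free abelian group (resp. monoid) on symbols $\bw_{i,a}$ with $i\in I$, $a\in\Z$, and put
$$\bal_{i,a}=\bw_{i,a-1}\bw_{i,a+1}\prod_{j\sim i}\bw_{j,a}^{-1}.$$
For $\bw\in\cP^+$ we have the standard (local Weyl) module $M(\bw)$ and its simple quotient $V(\bw)$. The finite--dimensional modules with composition factors of this form make up a rigid monoidal category $\mathscr F$.

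The $q$--character records the dimensions of the $\ell$--weight spaces, and is an injective ring homomorphism $\mathcal K_0(\mathscr F)\to\Z[\cP]$, see \cite{FR}. The $\ell$--weight $\bw$ occurs once in $V(\bw)$. Every $\ell$--weight of $V(\bw)$ has the form
\begin{equation}\label{below}
\bp=\bw\prod_{i,a}\bal_{i,a}^{-v_{i,a}},\qquad v_{i,a}\ge0,
\end{equation}
see \cite{FM}. For $\bw=\prod\bw_{i,a}^{w_{i,a}}$ and $\bp$ as in \eqref{below}, set
$$d(\bp,\bw)=\sum_{i,a}v_{i,a}\Big(w_{i,a-1}+w_{i,a+1}-v_{i,a}-v_{i,a-2}+\sum_{j\sim i}v_{j,a-1}\Big).$$

\subsection{$R$--matrices}\label{rmat}
Write $X_z$ for the shift of a module $X$ by the spectral parameter $z$. The universal $R$--matrix gives intertwiners $\mathcal R_{X,Y}(z):X_z\otimes Y\to Y\otimes X_z$ with formal power series coefficients. They are natural in $X$ and $Y$ and satisfy the hexagon identities. If $X=V(\bp)$ and $Y=V(\bp')$, then $X_z\otimes Y$ is absolutely simple over $\C(z)$ and
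$$\mathcal R_{X,Y}(z)=f_{\bp,\bp'}(z)R_{X,Y}(z),\qquad R_{Y,X}(z^{-1})R_{X,Y}(z)=1.$$
Here $R_{X,Y}(z)$ is the normalized $R$--matrix. It is rational in $z$ and exchanges the two highest weight vectors (see \cite{Ka}).

The scalar $f_{\bp,\bp'}$ is the eigenvalue of the Cartan factor of the universal $R$--matrix \cite{Da}, \cite[Section 4]{FR}. It extends to a bimultiplicative function on $\cP\times\cP$, and
\begin{equation}\label{psi}
f_{\bw_{i,a},\bal_{j,b}}(z)=\psi(q^{a-b}z)^{\delta_{ij}},\quad f_{\bal_{j,b},\bw_{i,a}}(z)=\psi(q^{b-a}z)^{\delta_{ij}},\qquad\psi(z)=\frac{q-z}{1-qz}.
\end{equation}
Other conventions invert $z$ or $\psi$, which does not affect what follows.

\begin{lem}
For $\bp$ as in \eqref{below}, the rational function $f_{\bp,\bp}/f_{\bw,\bw}$ takes the value $(-1)^{d(\bp,\bw)}$ at $z=1$.
\end{lem}
\begin{proof}
Let $x,y$ run over $I\times\Z$. By bimultiplicativity,
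$$\frac{f_{\bp,\bp}}{f_{\bw,\bw}}=\prod_x(f_{\bw,\bal_x}f_{\bal_x,\bw})^{-v_x}\prod_{\{x,y\},\,x\ne y}(f_{\bal_x,\bal_y}f_{\bal_y,\bal_x})^{v_xv_y}\prod_xf_{\bal_x,\bal_x}^{\,v_x^2}.$$
Since $\psi(z^{-1})=\psi(z)^{-1}$, we have $f_{\bal_x,\bp'}(z)=f_{\bp',\bal_x}(z^{-1})^{-1}$ for all $\bp'\in\cP$. Hence $f_{\bp',\bal_x}f_{\bal_x,\bp'}$ takes the value $(-1)^o$ at $z=1$, where $o$ is the order of $f_{\bp',\bal_x}$ at that point. If $x=(i,a)$, then by \eqref{psi} the integer $o$ is the exponent of $\bw_{i,a+1}$ in $\bp'$ minus that of $\bw_{i,a-1}$.

For $\bp'=\bw$ this gives $o\equiv w_{i,a+1}+w_{i,a-1}$ modulo $2$. For $\bp'=\bal_y$ the integer $o$ is odd exactly when $y=(i,a\pm2)$, or $y=(j,a\pm1)$ with $j\sim i$. Finally $f_{\bal_x,\bal_x}(z)=(q^2-z)/(1-q^2z)$, which equals $-1$ at $z=1$. Multiplying these signs proves the lemma.
\end{proof}

\subsection{Hyperbolic restriction}\label{hyp}
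Let $T=\C^\times$, so that $H^\bullet_T(\mathrm{pt})=\C[u]$ with $\deg u=2$. Let $E=E^0\oplus E^+\oplus E^-$ be a $T$--module with weights $0,1,-1$. We write $H^\bullet_{T,Z}(\cF)$ for equivariant cohomology with supports in $Z\subset E$, and $\delta_0$ for the skyscraper sheaf at the origin.

Let $g_\pm$ be the inclusion of $E^0\oplus E^\pm$ in $E$ and $p_\pm$ its projection to $E^0$. Set $\Hyp^\pm\cF=(p_\pm)_*g_\pm^!\cF$. By Braden's theorem \cite{Br}, these functors preserve purity and are exchanged by Verdier duality.

\subsection{Graded quiver varieties}\label{nak}
Fix $\bw=\bw_1\bw_2$ with $\bw_1,\bw_2\in\cP^+$. For $\bp$ as in \eqref{below}, the graded quiver variety $\mathfrak M(\bp,\bw)$ is empty or smooth of dimension $d(\bp,\bw)$. It maps projectively to an affine variety $\mathfrak M_0(\bw)$. Let $\cL_{\bp}$ be the direct image of its constant perverse sheaf, and put $\cL=\cL(\bw)=\bigoplus_{\bp}\cL_{\bp}$.

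Let $T$ scale the part of the framing that belongs to $\bw_1$. The matrix coefficients of paths between framing vertices embed $\mathfrak M_0(\bw)$ in a space $E$ as in Section \ref{hyp}. Put $\mathbb O=\C[[u]]$, $\mathbb K=\C((u))$ and $z=e^u$. A hat denotes completion with respect to the degree.

\begin{prop}\leavevmode
\begin{enumerate}
\item[(i)] We have $\cL\cong\bigoplus_{\bp\in\cP^+}V(\bp)\otimes\IC_{\bp}$, where $\bp$ is as in \eqref{below}, the $V(\bp)$ are suitably graded, and the $\IC_{\bp}$ are distinct intersection cohomology complexes. Moreover $\IC_{\bp}$ is a summand of $\cL_{\bp}$, and $\cL_{\bw}=\IC_{\bw}=\delta_0$. There is a homomorphism $\bU\to\widehat{\Ext}{}^\bullet_T(\cL,\cL)$ which induces the simple module structure on each $V(\bp)$.
\item[(ii)] The costalk of $\cL_{\bp}$ at $0$ lies in degrees congruent to $d(\bp,\bw)$ modulo $2$. Hence $H^\bullet_{T,\{0\}}(\IC_{\bp})$ is free over $\C[u]$ and lies in degrees of that parity.
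\item[(iii)] The $\bU\otimes\mathbb O$--modules $\widehat H^\bullet_{T,E^+}(\cL)$ and $\widehat H^\bullet_{T,E^-}(\cL)$ are isomorphic to $M(\bw_1)_z\otimes M(\bw_2)$ and $M(\bw_2)\otimes M(\bw_1)_z$. The highest weight lines come from the summand $\cL_{\bw}$.
\item[(iv)] Up to shifts of direct summands, $\Hyp^\pm\cL\cong\cL(\bw_1)\boxtimes\cL(\bw_2)$.\qed
\end{enumerate}
\end{prop}

Parts (i) and (ii) are in \cite[Sections 7 and 14]{Na1}. Part (iii) is the tensor product theorem \cite[Theorem 6.12]{Na2}, completed at the given parameters and transferred to homology by localization and Riemann--Roch, as in \cite{FH}. Conventions only decide which sign gives which order of the factors. Part (iv) is in \cite{VV}.

\section{Tame families and reductive groups}\label{sec2}

\subsection{The main theorem}
\begin{defn}
A family $V_j=V(\bw_j)$, $1\le j\le k$, of simple modules is \emph{tame} if $R_{V_j,V_l}(z)$ is regular at $z=1$ for all $j,l$, including $j=l$.
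\end{defn}

These $R$--matrices are then invertible at $z=1$. For $\ba\in\Z_{\ge0}^k$ put
$$V^{\ba}=V_1^{\otimes a_1}\otimes\cdots\otimes V_k^{\otimes a_k},\qquad\bw^{\ba}=\bw_1^{a_1}\cdots\bw_k^{a_k}.$$
Suppose that $G\subset\prod_jGL(U_j)$ is a reductive subgroup containing the centre. Let $\Pol_{\ba}(G)$ be the category of direct sums of summands of $U_1^{\otimes a_1}\otimes\cdots\otimes U_k^{\otimes a_k}$, and let $\Pol(G)=\bigoplus_{\ba}\Pol_{\ba}(G)$. For connected $G$, we write $U(\lambda)$ for the irreducible representation of highest weight $\lambda$.

\begin{thm}\label{main}
Let $V_1,\dots,V_k$ be a tame family. There are finite--dimensional vector spaces $U_j$ and a connected reductive group $G\subset\prod_jGL(U_j)$, containing the centre and irreducible on each $U_j$, together with a $\C$--linear monoidal functor $\Phi:\Pol(G)\to\mathscr F$ having the following properties.
\begin{enumerate}
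\item[(i)] We have $\Phi(U_j)=V_j$, and $\Phi$ takes the flip of $U_j\otimes U_l$ to $R_{V_j,V_l}(1)$.
\item[(ii)] The functor $\Phi$ takes irreducible representations to simple modules and is fully faithful on each $\Pol_{\ba}(G)$. In particular every $V^{\ba}$ is semisimple.
\item[(iii)] If $\bp(\lambda)$ is defined by $\Phi(U(\lambda))\cong V(\bp(\lambda))$, then $\bp(\lambda+\mu)=\bp(\lambda)\bp(\mu)$.
\end{enumerate}
\end{thm}

The proof is given in Sections \ref{lattice}--\ref{group}.

\subsection{Consequences}\label{conseq}
For a tame module $V$ we write $\mathbb S_\lambda V$ and $\wedg^jV$ for the Schur functors defined by the symmetry $R_{V,V}(1)$. The Specht module of a partition $\lambda$ is denoted $\mathrm{Sp}_\lambda$.

\begin{cor}\leavevmode
\begin{enumerate}
\item[(i)] The module $\Phi(U(\lambda))$ is real if and only if $\dim U(\lambda)=1$. So a tame family consists of real modules if and only if $G$ is a torus.
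\item[(ii)] Let $V=V(\bw)$ be tame and correspond to $U(\lambda)$. Then $V(\bw^m)\cong\Phi(U(m\lambda))$. The classes $[V(\bw^m)]$, $m\ge0$, satisfy a linear recurrence over the fraction field of $\mathcal K_0(\mathscr F)$, of order equal to the size of the Weyl group orbit of $\lambda$.
\item[(iii)] Let $V$ be any simple module such that $V\otimes V$ has length two. Then $V$ is tame, and $G=GL_N$ for some $N\ge2$. Hence
$$V^{\otimes a}\cong\bigoplus_\lambda\mathrm{Sp}_\lambda\otimes\mathbb S_\lambda V,$$
where $\lambda$ runs over the partitions of $a$ with at most $N$ rows, and the $\mathbb S_\lambda V$ are simple and pairwise non--isomorphic.
\end{enumerate}
\end{cor}
\begin{proof}
Part (i) follows from Theorem \ref{main}(ii). Part (ii) follows from Theorem \ref{main}(iii) and Weyl's character formula, which expresses the character of $U(m\lambda)$ as a fixed linear combination of the $e^{m\eta}$ with $\eta$ in the orbit of $\lambda$.

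For (iii), write $V=V(\bw)$. The module $V\otimes V$ is multiplicity free, because $V(\bw^2)$ occurs once. Suppose that $R_{V,V}(z)$ had a pole at $1$. Its leading coefficient $\rho$ would be a non--zero endomorphism of $V\otimes V$, with $\rho^2=0$ since $R_{V,V}(z^{-1})R_{V,V}(z)=1$. Each composition factor of the image of $\rho$ would then occur twice. So $V$ is tame.

The rest is Larsen's alternative. We have $\dim\End_G(U\otimes U^*)=\dim\End_G(U\otimes U)=2$, so $\mathfrak{sl}(U)$ is an irreducible $G$--module. The derived Lie algebra of $G$ is a non--zero submodule, since $G$ is connected and irreducible on $U$. Hence $G=GL(U)$.
\end{proof}

\subsection{Two lattices}\label{lattice}
Let $E$ be as in Section \ref{hyp}. For $\cF\in D^b_T(E)$, let $\Lambda^\pm(\cF)$ be the image of $H^\bullet_{T,E^\pm}(\cF)$ in the localized stalk $H^\bullet_T(\cF_0)[u^{-1}]$. By the localization theorem, both $\Lambda^+(\cF)[u^{-1}]$ and $\Lambda^-(\cF)[u^{-1}]$ equal the image of $H^\bullet_{T,\{0\}}(\cF)[u^{-1}]$.

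\begin{lem}
Let $\cF$ be the intersection cohomology complex of a $T$--stable closed subvariety of $E$, and assume that $H^\bullet_{T,\{0\}}(\cF)$ is free over $\C[u]$. Let $m^\pm(\cF)$ be the graded multiplicity space of $\delta_0$ in $\Hyp^\pm\cF$.
\begin{enumerate}
\item[(i)] We have $\Lambda^\pm(\cF)\cong m^\pm(\cF)\otimes\C[u]$, and $m^-(\cF)$ is the graded dual of $m^+(\cF)$.
\item[(ii)] If $\Lambda^+(\cF)=\Lambda^-(\cF)$, then $m^\pm(\cF)$ is concentrated in degree $0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The complex $\Hyp^\pm\cF$ is pure and $T$ acts trivially on $E^0$. So it is a direct sum of shifted simple perverse sheaves, and its equivariant stalk at $0$ is free over $\C[u]$. For a simple perverse sheaf other than $\delta_0$, the map from the costalk at $0$ to the stalk is zero. Hence the image of this map for $\Hyp^\pm\cF$ is $m^\pm(\cF)\otimes\C[u]$.

The costalk of $\Hyp^\pm\cF$ is $H^\bullet_{T,E^\pm}(\cF)$. Its stalk, being free, embeds in $H_T^\bullet(\cF_0)[u^{-1}]$ by the localization theorem. This gives the first assertion. The second holds because $\cF$ is self--dual.

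(ii) By (i) it is enough to prove that $\Lambda^+(\cF)+\Lambda^-(\cF)$ is generated in degrees $\le0$. Let $p:E\to Y=E/\!/T$ be the affine quotient. Let $K\in D^+(Y)$ be the direct image of $\cF$ under $[E/T]\to Y$. It carries an operator $u:K\to K[2]$.

The complex $K$ is pure. Indeed, it is an extension of the contributions of $E^0\oplus E^+$ and of its complement. The first is $\Hyp^+\cF\otimes\C[u]$. The group $T$ acts freely on the complement, with a quotient that is projective over $Y$, so the second is pure of the same weight. Thus the perverse cohomology sheaves ${}^pH^jK$ are semisimple, and each bounded truncation of $K$ splits \cite{BBD}. Consequently the image of the costalk of $K$ at $0$ in its stalk is the graded $\C[u]$--module
$$P=\bigoplus_j\Hom(\delta_0,{}^pH^jK).$$

The cone of $u:K[-2]\to K$ is the non--equivariant direct image $p_*\cF$. Since $p$ is affine, this lies in perverse degrees $\le0$ by Artin's vanishing theorem. So $u:{}^pH^{j-2}K\to{}^pH^jK$ is surjective for $j>0$, and $P$ is generated in degrees $\le0$.

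Now $p^{-1}(0)=E^+\cup E^-$, so the costalk of $K$ at $0$ is $H^\bullet_{T,E^+\cup E^-}(\cF)$. Its map to $H^\bullet_T(\cF_0)$ factors through the stalk of $K$. Therefore its image in $H^\bullet_T(\cF_0)[u^{-1}]$ is a quotient of $P$. It remains to see that this image is $\Lambda^+(\cF)+\Lambda^-(\cF)$.

The map $H^\bullet_{T,\{0\}}(\cF)\to H^\bullet_{T,E^+}(\cF)$ is injective, because its source is free and it becomes bijective on inverting $u$. The Mayer--Vietoris sequence then shows that
$$H^\bullet_{T,E^+}(\cF)\oplus H^\bullet_{T,E^-}(\cF)\to H^\bullet_{T,E^+\cup E^-}(\cF)$$
is surjective, as required.
\end{proof}

\subsection{Proof of Theorem \ref{main}: Semisimplicity}\label{ss}
\begin{prop}
Let $X=V(\bw_1)$ and $Y=V(\bw_2)$ be simple modules such that $R_{X,Y}(z)$ is regular and invertible at $z=1$. Then $X\otimes Y$ is semisimple, and $d(\bp,\bw_1\bw_2)$ is even for each summand $V(\bp)$.
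\end{prop}
\begin{proof}
We use the notation of Section \ref{nak}. By Proposition \ref{nak}(ii), Lemma \ref{lattice} applies to each $\IC_{\bp}$. The spaces
$$\Lambda^\pm=\Lambda^\pm(\cL)=\bigoplus_{\bp}V(\bp)\otimes\Lambda^\pm(\IC_{\bp})$$
are modules for $\Ext_T^\bullet(\cL,\cL)$. So their completions are $\bU\otimes\mathbb O$--modules with the same span over $\mathbb K$. They are free over $\mathbb O$, of rank $\dim X\dim Y$ by Proposition \ref{nak}(i),(iv).

By Proposition \ref{nak}(iii), $\widehat\Lambda^+$ is a quotient of $M(\bw_1)_z\otimes M(\bw_2)$. Over $\mathbb K$ the latter is an $\ell$--highest weight module with simple quotient $X_z\otimes Y$. Comparing dimensions, the two quotients agree over $\mathbb K$. Both are torsion free, so $\widehat\Lambda^+\cong X_z\otimes Y$ over $\mathbb O$. In the same way $\widehat\Lambda^-\cong Y\otimes X_z$.

The identity map of the common span is therefore a multiple of $R_{X,Y}(z)$. The multiple is a unit of $\mathbb O$, because the highest weight line comes from $\delta_0$ and $\Lambda^+(\delta_0)=\Lambda^-(\delta_0)$. The hypothesis now says that $\Lambda^+(\IC_{\bp})=\Lambda^-(\IC_{\bp})$ for all $\bp$. By Lemma \ref{lattice}, every $m^+(\IC_{\bp})$ is concentrated in degree $0$. Hence $\Ext_T^{>0}(\IC_{\bp},\IC_{\bp'})$ acts by zero on
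$$X\otimes Y\cong\Lambda^+/u\Lambda^+=\bigoplus_{\bp}V(\bp)\otimes m^+(\IC_{\bp}).$$
By Proposition \ref{nak}(i), this is a decomposition of $\bU$--modules.

Finally, $\Lambda^+(\IC_{\bp})$ lies in degrees congruent to $d(\bp,\bw)$ modulo $2$, by Proposition \ref{nak}(ii). If $V(\bp)$ occurs, it has a non--zero element of degree $0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}: The symmetry}\label{sym}
Fix a tame family. Let $\cT_{\ba}$ be the full subcategory of $\mathscr F$ whose objects are the summands of direct sums of copies of $V^{\ba}$. Let $\cT=\bigoplus_{\ba}\cT_{\ba}$, with no non--zero morphisms between different degrees. Since $V_j\otimes V_l\cong V_l\otimes V_j$, this is a monoidal category. For $X\in\cT_{\ba}$ and $Y\in\cT_{\bb}$ put
$$c_{X,Y}(z)=f_{\bw^{\ba},\bw^{\bb}}(z)^{-1}\mathcal R_{X,Y}(z).$$
For $X=V^{\ba}$ and $Y=V^{\bb}$ this is a product of the $R_{V_j,V_l}(z)$. By naturality it follows that, for all $X$ and $Y$, the map $c_{X,Y}(z)$ is rational, is regular at $z=1$, and satisfies $c_{Y,X}(z^{-1})c_{X,Y}(z)=1$. The maps $c_{X,Y}=c_{X,Y}(1)$ make $\cT$ a symmetric monoidal category.

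\begin{lem}
Every $V^{\ba}$ is semisimple. If $X\in\cT_{\ba}$ is simple with highest weight vector $v$, then $c_{X,X}(v\otimes v)=v\otimes v$.
\end{lem}
\begin{proof}
For $X=V(\bp)$, the eigenvalue on $v\otimes v$ is the value at $1$ of $f_{\bp,\bp}/f_{\bw^{\ba},\bw^{\ba}}$. We argue by induction on $\sum a_j$, the case $\ba=0$ being trivial. Write $V^{\ba}\cong V^{\bb}\otimes V_j$, and let $Y=V(\bp')$ be a summand of the semisimple module $V^{\bb}$. We have
$$c_{Y,V_j}(z)=\kappa(z)R_{Y,V_j}(z),\qquad c_{V_j,Y}(z)=\kappa'(z)R_{V_j,Y}(z),$$
where $\kappa=f_{\bp',\bw_j}/f_{\bw^{\bb},\bw_j}$ and $\kappa'=f_{\bw_j,\bp'}/f_{\bw_j,\bw^{\bb}}$. Evaluating on highest weight vectors shows that $\kappa$ and $\kappa'$ are regular at $1$, with $\kappa(1)\kappa'(1)=1$. So $R_{Y,V_j}(z)$ is regular and invertible at $1$. By Proposition \ref{ss}, the module $Y\otimes V_j$ is semisimple, and hence so is $V^{\ba}$.

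For a summand $V(\bp)$ of $Y\otimes V_j$ we have
$$\frac{f_{\bp,\bp}}{f_{\bw^{\ba},\bw^{\ba}}}=\frac{f_{\bp,\bp}}{f_{\bp'\bw_j,\bp'\bw_j}}\cdot\frac{f_{\bp',\bp'}}{f_{\bw^{\bb},\bw^{\bb}}}\cdot\kappa\kappa'.$$
At $z=1$ the first factor is $1$ by Lemma \ref{rmat} and Proposition \ref{ss}. The second is $1$ by induction, and we have just seen that the third is $1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}: Exterior powers}\label{ext}
The $\ell$--weights of the $V_j$ generate a lattice of finite rank. Order it lexicographically by means of integer valued homomorphisms $\phi_1,\dots,\phi_m$ that separate its points. We take $\phi_1$ to be the pairing of the weight with the sum of the positive coroots.

For non--zero $X\in\cT_{\ba}$, let $\lead X$ be the largest $\ell$--weight of $X$. Then $\lead V(\bp)=\bp$, the function $\lead$ is multiplicative on tensor products, and on a direct sum it is the maximum.

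Let $\mu=\lead X$. The $\ell$--weight space $X_\mu$ is spanned by the highest weight vectors of the summands isomorphic to $V(\mu)$. By Lemma \ref{sym} and naturality, the symmetric group $\mathfrak S_p$ acts on $(X^{\otimes p})_{\mu^p}=X_\mu^{\otimes p}$ by permuting the factors. Let $\Psi^p(X)\in\Z[\cP]$ record the traces of a $p$--cycle on the $\ell$--weight spaces of $X^{\otimes p}$. It follows that
\begin{equation}\label{adams}
\Psi^p(X)=(\dim X_\mu)\,\mu^p+\text{smaller terms}.
\end{equation}

\begin{prop}
For each $V=V_j$ we have $\wedg^lV=0$ for large $l$.
\end{prop}
\begin{proof}
Suppose not. Let $\chi_l$ be the $q$--character of $\wedg^lV$, and put $\mu_l=\lead\wedg^lV$ and $\eta_l=\mu_l/\mu_{l-1}$. By Pieri's rule, $\wedg^{l-1}V\otimes\wedg^{l+1}V$ is a summand of $\wedg^lV\otimes\wedg^lV$. So the sequence $\eta_l$ is non--increasing.

Since $\mu_l$ is a product of $l$ of the $\ell$--weights of $V$, each integer sequence $\phi_s(\eta_l)$ has bounded averages. Hence $\phi_1(\eta_l)$ is eventually constant, then so is $\phi_2(\eta_l)$, and so on. Thus there are $\nu$, $\eta$ and $l_0$ such that $\mu_l\le\nu\eta^l$ for all $l$, with equality exactly when $l\ge l_0$. Let $g_l$ be the coefficient of $\nu\eta^l$ in $\chi_l$. It is a positive integer for $l\ge l_0$ and is zero otherwise. Put $h(t)=\sum_lg_l(-t)^l$.

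Schur functors multiply and compose in $\cT$ according to the usual rules for symmetric functions, and $\Psi^p$ is plethysm by the $p$th power sum. The identity $\prod_{\zeta^p=1}(1-\zeta tx)=1-t^px^p$ therefore gives
$$\prod_{\zeta^p=1}\Big(\sum_l\chi_l\,(-\zeta t)^l\Big)=\sum_l\Psi^p(\wedg^lV)\,(-t^p)^l.$$
Take the coefficient of $\nu^p\eta^st^s$ for each $s$, and use \eqref{adams}. The result is
$$\prod_{\zeta^p=1}h(\zeta t)=h(t^p)\qquad\text{for all }p\ge1.$$
The lowest terms for $p=2$ give $g_{l_0}=1$. So $h=(-t)^{l_0}\theta(t)$ with $\theta(0)=1$, and $\theta$ satisfies the same equations. Write $\log\theta=-\sum_s\theta_st^s/s$. The equations give $\theta_p=\theta_1$ for all $p$, and $\theta_1=g_{l_0+1}$. Hence $\theta=(1-t)^{g_{l_0+1}}$ is a polynomial. This contradicts $g_l>0$ for all $l\ge l_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}: The group}\label{group}
Let $N_j$ be maximal with $\wedg^{N_j}V_j\ne0$. Put $H=\prod_jGL_{N_j}$ and $D=\bigotimes_j\wedg^{N_j}V_j$. A Schur functor with more than $N_j$ rows kills $V_j$. So classical Schur--Weyl duality gives a symmetric monoidal functor $\Pol(H)\to\cT$, which sends the $j$th standard representation to $V_j$ and the product of the determinants to $D$. In particular $c_{D,D}$ is the identity.

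\subsubsection{}
We claim that $D\otimes-$ is fully faithful on $\cT$. The argument is adapted from \cite{KKKO}. Faithfulness is clear. Let $\varphi:D\otimes X\to D\otimes Y$ be a morphism. We have $c_{D,D\otimes X}=1_D\otimes c_{D,X}$, and similarly for $Y$. Naturality therefore gives
$$\varphi\otimes1_D=1_D\otimes(c_{D,Y}\,\varphi\,c_{D,X}^{-1}).$$
This identity of linear maps forces $\varphi=1_D\otimes\varphi'$ for some linear map $\varphi':X\to Y$. Tensor on the left with the dual ${}^*D$, and compose with the surjective evaluation map ${}^*D\otimes D\to\C$. This shows that $\varphi'$ is $\bU$--linear, and the claim follows.

\subsubsection{}
Since $c_{D,D}$ is the identity, we may invert $D$ formally. We obtain a symmetric monoidal category $\cT[D^{-1}]$, graded by $\Z^k$, with objects $X\otimes D^{-s}$. By the claim it is semisimple and contains $\cT$ as a full subcategory.

The functor $\Pol(H)\to\cT$ extends to $\Rep H\to\cT[D^{-1}]$, and every object of the target is a summand of an object in the image. So every object has a dual and is killed by some exterior power. The category is generated by the $V_j$ and their duals. By Deligne's theorem \cite[Theorem 7.1]{De}, we have $\cT[D^{-1}]\simeq\Rep G$ for a complex linear algebraic group $G$.

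Let $U_j$ correspond to $V_j$. Then $G$ embeds in $\prod_jGL(U_j)$. The grading shows that $G$ contains the centre, and semisimplicity shows that it is reductive. The subcategory $\cT$ corresponds to $\Pol(G)$. Let $\Phi$ be this equivalence followed by the functor that forgets degrees. Then parts (i) and (ii) of the theorem hold.

\subsubsection{}
Extend $\lead$ multiplicatively to $\cT[D^{-1}]$. Non--isomorphic simple objects of the same degree have different values of $\lead$. Let $X$ be an irreducible representation of the component group of $G$. It has degree $0$. The elements $\lead(X^{\otimes s})=(\lead X)^s$ lie in a finite set, since the component group has finitely many irreducible representations. So $\lead X=\mathbf 1$ and $X$ is trivial. Hence $G$ is connected.

Finally, put $\bp(\lambda)=\lead U(\lambda)$, and let $\nu\le\lambda$ be dominant weights. Every weight of $U(\nu)$ is a weight of $U(\lambda)$. For sufficiently dominant $\kappa$, the highest weights of $U(\lambda)\otimes U(\kappa)$ are the sums of $\kappa$ and the weights of $U(\lambda)$, and likewise for $\nu$. So every constituent of $U(\nu)\otimes U(\kappa)$ occurs in $U(\lambda)\otimes U(\kappa)$, and therefore $\bp(\nu)\le\bp(\lambda)$. It follows that the maximum of $\lead$ over the constituents of $U(\lambda)\otimes U(\mu)$ is attained at $U(\lambda+\mu)$. This proves (iii) and completes the proof of the theorem.\qed

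\section{Kirillov--Reshetikhin modules and their duals}\label{sec3}
In this section the Lie algebra is $\mathfrak{sl}_{n+1}$, and $\bw_{0,a}=\bw_{n+1,a}=\mathbf 1$.

\subsection{}
Let $2i\le n+1$ and $r\ge2$. Let $b_1<\cdots<b_r$ be integers of the same parity with $b_r-b_1<2i$. Consider the higher order Kirillov--Reshetikhin module and its dual,
$$W=V(\bw_{i,b_1}\cdots\bw_{i,b_r}),\qquad{}^*W=V(\bw_{n+1-i,b_1-n-1}\cdots\bw_{n+1-i,b_r-n-1}).$$
This includes the ordinary Kirillov--Reshetikhin modules with $2\le r\le i$. For $0\le j\le r$ define
$$\bp_j=\prod_{k=1}^j\bw_{n+1-i,\,b_k-n-1}\,\bw_{i,\,b_{r+1-k}}\prod_{k=1}^{r-j}\bw_{h_{jk},\,m_{jk}-i}\;\bw_{n+1-h_{jk},\,m_{jk}+i-n-1},$$
where $h_{jk}=\frac12(b_{k+j}-b_k)$ and $m_{jk}=\frac12(b_{k+j}+b_k)$. Then $\bp_0=\mathbf 1$, and $V(\bp_1)$ is the imaginary module constructed by Brito and Chari in \cite[Section 4]{BC}. We set $V(\bp_j)=0$ if $j<0$ or $j>r$.

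\begin{thm}\label{kr}
The module $V=V(\bp_1)$ is tame, its group is $GL_r$, and $\wedg^jV\cong V(\bp_j)$. Moreover:
\begin{enumerate}
\item[(i)] $[W\otimes{}^*W]=\sum_{j=0}^r[\wedg^jV]$.
\item[(ii)] For a partition $\lambda$ with at most $r$ rows and transpose $\lambda'$, put $\bp_\lambda=\prod_j\bp_j^{\lambda_j-\lambda_{j+1}}$. Then
$$V^{\otimes a}\cong\bigoplus_{|\lambda|=a}\mathrm{Sp}_\lambda\otimes V(\bp_\lambda),\qquad[V(\bp_\lambda)]=\det\big([V(\bp_{\lambda'_k-k+l})]\big)_{k,l}.$$
\end{enumerate}
\end{thm}

\begin{ex}
For $n=3$, $i=2$ and $(b_1,b_2)=(4,6)$ we have
$$\bp_1=\bw_{2,0}\bw_{1,3}\bw_{3,3}\bw_{2,6},\qquad\bp_2=\bw_{2,0}\bw_{2,2}\bw_{2,4}\bw_{2,6}.$$
So $V$ is Leclerc's module, and the Clebsch--Gordan rule for $GL_2$ becomes
$$V(\bp_1^s)\otimes V(\bp_1^t)\cong\bigoplus_{p=0}^{\min\{s,t\}}V(\bp_1^{s+t-2p}\bp_2^p).$$
\end{ex}

We prove the theorem in a polynomial ring and then specialize.

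\subsection{The dual canonical basis of a matrix ring}\label{basis}
Let $x=(x_{kl})$ be a $2r\times2r$ matrix of indeterminates. Monomials are written $x^{\fm}$, where $\fm$ is a matrix of non--negative integers, and a permutation is identified with its matrix. A \emph{move} replaces a factor $x_{kl}x_{k'l'}$, where $k<k'$ and $l<l'$, by $x_{kl'}x_{k'l}$. We use the following properties of the dual canonical basis $\{L_{\fm}\}$ of $\Z[x]$.

\begin{enumerate}
\item[(B1)] $L_{\fm}-x^{\fm}$ is a combination of monomials obtained from $x^{\fm}$ by one or more moves. Minors belong to the basis. For a permutation $\sigma$, with $w_\circ$ the longest element,
$$L_\sigma=\sum_{\tau\ge\sigma}\sgn(\sigma\tau)P_{w_\circ\tau,w_\circ\sigma}(1)\,x^\tau.$$
\item[(B2)] Let $\beta_k$ and $\gamma_l$ be strictly increasing sequences of integers. Send $x_{kl}$ to $[V(\bw_{\gamma_l-\beta_k,\gamma_l+\beta_k})]$ if $0\le\gamma_l-\beta_k\le n+1$, and to $0$ otherwise. If $x^{\fm}$ has non--zero image, then $L_{\fm}$ is sent to the class of the simple module whose highest $\ell$--weight is the corresponding product. Otherwise $L_{\fm}$ is sent to $0$.
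\item[(B3)] Each $L_{\fm}$ is non--negative on totally non--negative matrices.
\item[(B4)] If the Schubert variety of $w_\circ\sigma$ is singular, then $L_\sigma^2$ is not a basis element.
\end{enumerate}

For (B1) and (B3) see \cite{RS2,Sk}. Property (B2) is the character formula of \cite{AS}, transported by the functor of \cite{CP}; see also \cite[Section 10]{LM18} and \cite{CDFL}. Property (B4) is part of the main theorem of \cite{LM18}.

Take $\beta_k=k$, $\gamma_l=2r+l$ and $n\ge4r$ in (B2). This embeds $\Z[x]$ in a Grothendieck ring and sends the basis to classes of simple modules. We call it the \emph{generic specialization}. It shows that the structure constants of the basis are non--negative.

We order monomials lexicographically, reading the variables row by row with $x_{11}$ largest. Then $x^{\fm}$ is the leading monomial of $L_{\fm}$.

\subsection{The polynomials $E_j$}\label{Ej}
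Divide $x$ into $r\times r$ blocks and define $E_0,\dots,E_r$ by
\begin{equation}\label{pencil}
x=\begin{pmatrix}\mathsf A&\mathsf B\\\mathsf C&\mathsf D\end{pmatrix},\qquad\sum_{j=0}^rE_jt^j=\det\begin{pmatrix}\mathsf A&\mathsf B\\(1-t)\mathsf C&\mathsf D\end{pmatrix}.
\end{equation}
Let $\sigma_j$ be the permutation that exchanges the intervals $[r-j+1,r]$ and $[r+1,r+j]$, preserving the order within each. The following lemma is a case of the theory of Temperley--Lieb immanants \cite{RS1}.

\begin{lem}
We have $E_j=L_{\sigma_j}$. If $0<j<r$, then $E_j^2$ is not a basis element.
\end{lem}
\begin{proof}
Let $s(\tau)$ be the number of entries of a permutation $\tau$ in the block $\mathsf C$. By \eqref{pencil}, the coefficient of $x^\tau$ in $E_j$ is $(-1)^j\sgn(\tau)\binom{s(\tau)}j$, and $\sgn(\sigma_j)=(-1)^j$.

The Schubert variety of $w_\circ\sigma_j$ is the preimage in the flag variety of the set of $r$--planes $\Pi\subset\C^{2r}$ with $\dim(\Pi\cap\C^r)\ge j$. Choosing a $j$--plane in $\Pi\cap\C^r$ resolves this set. The locus $\dim(\Pi\cap\C^r)=s$ has codimension $s^2-j^2$, and the fibre over it is the Grassmannian of $j$--planes in $\C^s$. So the resolution is small, and $P_{w_\circ\tau,w_\circ\sigma_j}(1)=\binom{s(\tau)}j$. Now apply (B1) and (B4).
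\end{proof}

\subsection{The key step}\label{key}
Define the \emph{weight} of $\prod_jE_j^{n_j}$ to be $\sum_jjn_j$. The leading monomial of this product is $x^{\sum n_j\sigma_j}$, and the matrices $\sigma_0,\dots,\sigma_r$ are linearly independent.

\begin{prop}
Let $L$ be a basis element occurring in a product $P=E_{j_1}\cdots E_{j_a}$ of weight $s$. Then $L$ is a linear combination of monomials in the $E_j$ of degree $a$ and weight $s$. In particular $L=L_{\sum n_j\sigma_j}$ for some $n_j\ge0$ with $\sum n_j=a$ and $\sum jn_j=s$.
\end{prop}
\begin{proof}
By (B3) we have $0\le L\le P$ on totally non--negative matrices. Adding a positive multiple of a row to an adjacent row preserves total non--negativity. If both rows lie in the same half of the matrix, this operation does not change $P$. So $L$ is a bounded polynomial in the multiple, and hence is constant in it. The same applies to columns.

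Totally non--negative matrices are Zariski dense, so $L$ is invariant under the group $SL_r^4$ generated by these operations. It has degree $a$ in each row and column. Thus $L$ and $P$ are semi--invariants of $GL_r^4$ with the same character.

A general matrix is conjugate under $GL_r^4$ to one of the form
$$x(Y)=\begin{pmatrix}1&1\\1&1+Y\end{pmatrix}.$$
There $E_j$ equals $e_{r-j}(Y)$, the elementary symmetric function of degree $r-j$ in the eigenvalues of $Y$. The polynomial $L(x(Y))$ is invariant under conjugation of $Y$, and has degree at most $a$ in each diagonal entry. So it is a polynomial of total degree at most $a$ in $e_1(Y),\dots,e_r(Y)$. It follows that $L=\Theta(E_0,\dots,E_r)$ for a form $\Theta$ of degree $a$. We bound the weights of its monomials from both sides.

A move never lowers the degree of a monomial in the block $\mathsf C$. By (B1), every monomial of $L$ therefore has degree at least $s$ in $\mathsf C$. At the matrix with $\mathsf A=\mathsf B=\mathsf D=1$ and $\mathsf C=\epsilon Y$, we have $L=O(\epsilon^s)$ and $E_j=\epsilon^je_j(Y)+O(\epsilon^{j+1})$. The $e_j(Y)$ with $j\ge1$ are algebraically independent and $\Theta$ is homogeneous. So every monomial of $\Theta$ has weight at least $s$.

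Next let $g,g'$ be totally positive, and put $x_\epsilon=g\,\mathrm{diag}(1_r,\epsilon1_r)\,g'$ for $\epsilon>0$. The Schur complement $\mathsf S=\mathsf D-\mathsf C\mathsf A^{-1}\mathsf B$ of $x_\epsilon$ is $O(\epsilon)$, and
$$\sum_jE_jt^j=\det\mathsf A\,\det(\mathsf S+t\,\mathsf C\mathsf A^{-1}\mathsf B).$$
Hence $E_j(x_\epsilon)=O(\epsilon^{r-j})$, and so $0\le L(x_\epsilon)\le P(x_\epsilon)=O(\epsilon^{ra-s})$. By Zariski density, $L(x_\epsilon)$ is divisible by $\epsilon^{ra-s}$ for arbitrary $g$ and $g'$. Take
$$g=\begin{pmatrix}1&0\\1&Y\end{pmatrix},\qquad g'=\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$
Then $x_\epsilon=x(\epsilon Y)$ and $E_j=\epsilon^{r-j}e_{r-j}(Y)$. So every monomial of $\Theta$ has weight at most $s$. The last assertion follows by taking leading monomials.
\end{proof}

\subsection{}\label{gl}
Let $(F_0,\dots,F_r)$ be either $(E_0,\dots,E_r)$ or $(E_r,\dots,E_0)$, and write $F_j=L_{\tau_j}$.

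\begin{lem}
Suppose that $F_1^2$ is a sum of two basis elements. Let $X$ be the simple module with class $F_1$ in the generic specialization. Then $X$ is tame with group $GL_r$, and $[\wedg^jX]=F_jF_0^{j-1}$ for $1\le j\le r$.
\end{lem}
\begin{proof}
By Corollary \ref{conseq}(iii), $X$ is tame with group $GL_N$ for some $N\ge2$. By Proposition \ref{key}, a summand of $X^{\otimes a}$ has class $L_{\sum n_j\tau_j}$ with $\sum n_j=\sum jn_j=a$. It is thus determined by the partition of $a$ with $n_j$ parts equal to $j$ for $1\le j\le r$. We call this partition its \emph{type}.

Let $j\le N$, and suppose that $\wedg^kX$ has type $(k)$ for all $k<j$. Let $\mu$ be a partition of $j$ other than $(j)$. By Theorem \ref{main}(iii), the Schur functor with column lengths $\mu$ has type $\mu$. So $\wedg^jX$ must have type $(j)$. By induction this holds for all $j\le N$, and in particular $N\le r$.

Among the monomials $\prod F_k^{n_k}$ with $\sum n_k=\sum kn_k=j$, the monomial $F_jF_0^{j-1}$ has the smallest leading monomial. If $F_k=E_{r-k}$, this is seen from the exponent of $x_{11}$. If $F_k=E_k$, all the leading monomials are diagonal in the first $r-j$ rows, and only that of $F_jF_0^{j-1}$ fails to be diagonal in the next row. Proposition \ref{key} now gives $[\wedg^jX]=F_jF_0^{j-1}$.

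The module $\wedg^NX$ is real. So $F_N^2F_0^{2N-2}$ is a basis element, and by positivity so is $F_N^2$. Lemma \ref{Ej} then forces $N=r$.
\end{proof}

\subsection{Proof of Theorem \ref{kr}}
By Proposition \ref{key} we have $E_1^2=L_{2\sigma_1}+c\,L_{\sigma_0+\sigma_2}$ for some $c\ge0$. To find $c$, apply (B2) with $n$ large and
$$(\beta_{r-1},\dots,\beta_{r+2})=(-2,-1,0,1),\qquad(\gamma_{r-1},\dots,\gamma_{r+2})=(0,1,2,3).$$
Extend these to increasing sequences with $\beta_k=\gamma_k$ for all other $k$. Neither basis element is sent to $0$. The image of $E_1$ is the class of Leclerc's module, whose square has length two (\cite{Le}; see also \cite[Section 3]{LM20}). Hence $c=1$.

Lemma \ref{gl} now applies to $F_j=E_j$. For $GL_r$, the tensor square of the $(r-1)$st exterior power has two constituents. So $E_{r-1}^2E_0^{2r-4}$ is a sum of two basis elements. By positivity and Lemma \ref{Ej}, the same is true of $E_{r-1}^2$.

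We may therefore apply Lemma \ref{gl} to $F_j=E_{r-j}$, and we keep this notation from now on. Pieri's rule and Theorem \ref{main}(iii) give
\begin{equation}\label{pieri}
F_1\cdot F_jF_0^{j-1}=L_{\tau_1+\tau_j+(j-1)\tau_0}+F_{j+1}F_0^j,\qquad1\le j\le r,
\end{equation}
where $F_{r+1}=0$.

Return to the given $n$. After a shift of spectral parameters we may assume that the numbers $y_k=\frac12(b_k-i)$ are integers. For $1\le k\le r$ put
$$\beta_k=y_k+i-n-1,\qquad\beta_{r+k}=\gamma_k=y_k,\qquad\gamma_{r+k}=y_k+i.$$
Both sequences are strictly increasing, because $y_r-y_1<i\le n+1-i$. The permutation $\tau_j=\sigma_{r-j}$ matches $\beta$'s with $\gamma$'s in the following pairs:
\begin{gather*}
(y_k+i-n-1,\ y_k),\quad(y_{r+1-k},\ y_{r+1-k}+i),\qquad1\le k\le j,\\
(y_k,\ y_{k+j}),\quad(y_{k+j}+i-n-1,\ y_k+i),\qquad1\le k\le r-j.
\end{gather*}
In each pair the difference lies in $[0,n+1]$. So (B2) sends $F_j$ to $[V(\bp_j)]$, and in particular $F_0$ to $1$. Equation \eqref{pieri} becomes
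\begin{equation}\label{pieri2}
[V][V(\bp_j)]=[V(\bp_1\bp_j)]+[V(\bp_{j+1})],\qquad1\le j\le r.
\end{equation}

The case $j=1$ and Corollary \ref{conseq}(iii) show that $V$ is tame and that its group is a general linear group. Suppose that $\wedg^jV\cong V(\bp_j)$ with $j\le r$. By Pieri's rule and Theorem \ref{main}(iii),
$$V\otimes\wedg^jV\cong V(\bp_1\bp_j)\oplus\wedg^{j+1}V.$$
Comparison with \eqref{pieri2} gives $\wedg^{j+1}V\cong V(\bp_{j+1})$. By induction $\wedg^rV\ne0=\wedg^{r+1}V$, so the group is $GL_r$.

Part (ii) now follows from Corollary \ref{conseq}(iii), Theorem \ref{main}(iii) and the dual Jacobi--Trudi identity. For part (i), put $t=1$ in \eqref{pencil} to get $\sum_jF_j=\det\mathsf A\det\mathsf D$. By (B1) and (B2), these two minors are sent to $[{}^*W]$ and $[W]$.\qed

\end{document}
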